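\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\def\TT{(T(t))_{t\geq 0}}
\newcommand{\e}{{\varepsilon}}

\begin{document}

\title[Optimal decay under arbitrary resolvent growth]{Optimal decay of operator semigroups under arbitrary resolvent growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every bound on the resolvent along the imaginary axis, we find the optimal rate of decay of smooth orbits of bounded Hilbert space $C_0$-semigroups. It is the rate for normal semigroups, with no loss. We also show that on $L^p$, $p\ne2$, the logarithmic correction of Batty and Duyckaerts is needed in full, even for contraction semigroups.
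\end{abstract}

\maketitle

\section{Introduction}

For many dissipative partial differential equations, it is much easier to estimate the solutions of the stationary problem at a given frequency than to estimate the energy at a given time. One therefore needs theorems which turn bounds of the first kind into bounds of the second kind without loss. In abstract terms, $A$ generates a bounded $C_0$-semigroup $\TT$ on a complex Banach space $X$, and one knows that
\begin{equation}\label{res}
i\R\subset\varrho(A),\qquad \|R(is,A)\|\le M(|s|),\quad s\in\R.
\end{equation}
Here and below, $M:[0,\infty)\to(0,\infty)$ is continuous and non-decreasing. The problem is to estimate $\|T(t)A^{-1}\|$, which governs the decay of classical solutions of $\dot x=Ax$. We refer to \cite{CST20} for a survey.

Put
$$
M_{\log}(s)=M(s)\bigl(\log(1+M(s))+\log(1+s)\bigr).
$$
The following estimate from \cite{BD08} holds in every Banach space.

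\begin{theorem}[Batty, Duyckaerts]\label{bd}
If $\TT$ is bounded and \eqref{res} holds, then for some $C>0$ and all large $t$,
$$
\|T(t)A^{-1}\|\le\frac{C}{M_{\log}^{-1}(t/C)}.
$$
\end{theorem}

For $M(s)=C(1+s)^\alpha$ this gives the rate $(\log t/t)^{1/\alpha}$. Borichev and Tomilov \cite[Theorem 2.4]{BT10} proved that in a Hilbert space the rate is $t^{-1/\alpha}$. Their theorem was extended to a class of regularly varying $M$ by Batty, Chill and Tomilov \cite{BCT16}, and then further by Rozendaal, Seifert and Stahn \cite{RSS19}. One says that $M$ has \emph{positive increase} if $M(\lambda s)\ge c\lambda^\alpha M(s)$ for some $c,\alpha>0$ and all $\lambda,s\ge1$. Let
$$
M_{\max}(s)=\max_{1\le\lambda\le s}M(s/\lambda)\log\lambda,\qquad s\ge1.
$$

\begin{theorem}[Rozendaal, Seifert, Stahn]\label{rss}
Let $\TT$ be a bounded $C_0$-semigroup on a Hilbert space satisfying \eqref{res}.
\begin{enumerate}
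\item[(a)] If $M$ has positive increase, then $\|T(t)A^{-1}\|={\rm O}(1/M^{-1}(t))$.
\item[(b)] If the operators $T(t)$ are normal, and $M(s)=\sup_{|r|\le s}\|R(ir,A)\|$ is unbounded, then $\|T(t)A^{-1}\|\sim 1/M_{\max}^{-1}(t)$.
\end{enumerate}
\end{theorem}

When neither positive increase nor normality is available, \cite[Section 4]{RSS19} gives an estimate in terms of an auxiliary function, which in general does not reach the rate in (b). The rate in (b) has been known to hold for non-normal semigroups also when $M$ is constant. Indeed, Wei \cite{We21} proved that $\|T(t)\|\le e^{\pi/2-t/M}$ for contraction semigroups, and Helffer and Sj\"ostrand \cite{HS21} obtained corresponding bounds for general semigroups.

We show that neither assumption is needed. For every bounded Hilbert space semigroup with $i\R\subset\varrho(A)$ and $K=\sup_{t\ge0}\|T(t)\|$, we prove that
\begin{equation}\label{pointwise}
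\|T(t)A^{-1}\|\le CK^4\sup_{s\in\R}\frac{\exp\bigl(-t/\|R(is,A)\|\bigr)}{\|A^{-1}\|^{-1}+|s|},\qquad t\ge0,
\end{equation}
with an absolute constant $C$. Under \eqref{res}, we obtain
\begin{equation}\label{mmax}
\|T(t)A^{-1}\|={\rm O}\Bigl(\frac1{M_{\max}^{-1}(t)}\Bigr),\qquad t\to\infty,
\end{equation}
for every $M$, and this rate is attained for every $M$ (Theorem \ref{main} and Remark \ref{normal}). There is no constant in front of $t$ in \eqref{mmax}, which matters when $M$ grows slowly. For instance, if $\|R(is,A)\|\le\log|s|$ for large $|s|$, then $\|T(t)A^{-1}\|={\rm O}(e^{-2\sqrt t})$.

These estimates come from a stronger fact: each orbit is dominated, at all times $t\ge1$ simultaneously, by an orbit of a diagonal semigroup on $\ell^2$ (Theorem \ref{dom}). This gives new information for polynomial $M$ as well. The relation $t^{1/\alpha}\|T(t)A^{-1}x\|\to0$ of \cite{BT10} improves to square integrability with respect to $dt/t$ (Corollary \ref{poly}). This settles the Hilbert space case of a question of Wakaiki \cite{Wa22}.

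It is also shown in \cite{BT10} that Theorem \ref{bd} is sharp for polynomial $M$. More general $M$ were treated in \cite{BBT16} and, most completely, by Debruyne and Seifert \cite{DS19}. The examples in these papers are shifts on specially constructed spaces of bounded functions. They leave open whether a smaller correction suffices in spaces with good geometry, which is known to help for unbounded semigroups \cite{RV18}. We show that on $L^p$ it does not. For every $M$ and every $p\in[1,\infty)$, $p\ne2$, we construct a contraction semigroup on $L^p(0,1)$ which satisfies \eqref{res} and
$$
\|T(t)A^{-1}\|\ge\frac{c}{M_{\log}^{-1}(Ct)}
$$
for all large $t$ (Theorem \ref{lp}).

We write $\sigma(A)$, $\varrho(A)$ and $D(A)$ for the spectrum, the resolvent set and the domain of $A$, and $R(\lambda,A)=(\lambda-A)^{-1}$. The letters $c,C$ stand for positive constants whose values may differ between formulas.

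Section \ref{Hilbert} contains the Hilbert space results. In Section \ref{mult} we use the Rudin--Shapiro recursion to build multiplier semigroups with small resolvents and slow decay. In Section \ref{Lp} we assemble them into the examples on $L^p$.

\section{Decay of orbits in Hilbert spaces}\label{Hilbert}

Throughout this section, $\TT$ is a bounded $C_0$-semigroup on a Hilbert space $H$, with generator $A$ such that $i\R\subset\varrho(A)$. We put
$$
K=\sup_{t\ge0}\|T(t)\|,\qquad R(\lambda)=R(\lambda,A),\qquad m(s)=\|R(is)\|^{-1}.
$$
For $n\in\Z$, let $I_n=[n-1,n+1]$. Let $\kappa_n(s)=\cos(\pi(s-n)/2)$ on $I_n$, and $\kappa_n=0$ elsewhere.

We need three lemmas. The first is standard.

\begin{lemma}\label{planch}
For $x\in H$ and $b>0$,
$$
\int_\R\|R(b+is)x\|^2\,ds\le\frac{\pi K^2}{b}\|x\|^2,\qquad
\sum_{n\in\Z}\|R(1+in)x\|^2\le4K^2\|x\|^2.
$$
\end{lemma}

\begin{proof}
The first inequality is Plancherel's theorem for $\tau\mapsto e^{-b\tau}T(\tau)x$. For the second, write $R(1+in)x=\int_0^{2\pi}e^{-in\tau}u(\tau)\,d\tau$, where
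$$
u(\tau)=\sum_{k\ge0}e^{-\tau-2\pi k}T(\tau+2\pi k)x.
$$
By Parseval's identity, the sum equals $2\pi\int_0^{2\pi}\|u(\tau)\|^2d\tau$, which is at most $\pi\coth(\pi)K^2\|x\|^2$.
\end{proof}

The next lemma is the key point. In its setting, the Neumann series gives the factor $\mu^2/(\mu-|a|)^2$. We show that after integration one power is enough. Inequality \eqref{pos} below is a counterpart, at a single frequency, of the weighted energy inequality in \cite{We21} and \cite{HS21}. We localize it by observing that its right-hand side is a multiple of a positive harmonic function.

\begin{lemma}\label{key}
Let $0<\mu\le1$, and suppose that $m\ge\mu$ on $I_n$. Then for $|a|<\mu$ and $x\in H$,
$$
\int_{I_n}\|R(a+is)x\|^2\kappa_n(s)\,ds\le\frac{12\mu}{\mu-|a|}\int_{I_n}\|R(is)x\|^2\kappa_n(s)\,ds.
$$
\end{lemma}

\begin{proof}
Let $s\in I_n$ and $|a|<\mu$. By the Neumann series, $\pm a+is\in\varrho(A)$. Put
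$$
v=R(a+is)x,\qquad w=R(-a+is)x,\qquad h(a,s)=\Re\langle v,w\rangle.
$$
Since $(is-A)v=x-av$ and $(is-A)w=x+aw$, we have
$$
\mu\|w-v\|\le\|(is-A)(w-v)\|=|a|\,\|w+v\|.
$$
Squaring and expanding, we get
\begin{equation}\label{pos}
(\mu^2-a^2)\bigl(\|v\|^2+\|w\|^2\bigr)\le2(\mu^2+a^2)\,h(a,s).
\end{equation}
Hence $h\ge0$, and
\begin{equation}\label{vh}
\|R(a+is)x\|^2\le\frac{4\mu}{\mu-|a|}\,h(a,s).
\end{equation}

The function $\lambda\mapsto\langle R(\lambda)x,R(-\bar\lambda)x\rangle$ is holomorphic. Therefore $h$ is harmonic in a neighbourhood of $(-\mu,\mu)\times I_n$. Moreover, $h$ is even in $a$, and $h(0,s)=\|R(is)x\|^2$. Let $G(a)=\int_{I_n}h(a,s)\kappa_n(s)\,ds$. Integrating by parts twice, we obtain
\begin{align*}
G''(a)&=-\int_{I_n}\partial_s^2h(a,s)\,\kappa_n(s)\,ds\\
&=\frac{\pi^2}4G(a)-\frac\pi2\bigl(h(a,n-1)+h(a,n+1)\bigr)\le\frac{\pi^2}4G(a).
\end{align*}
Thus $G'(a)\cosh(\pi a/2)-\frac\pi2G(a)\sinh(\pi a/2)$ is non-increasing. It vanishes at $0$ because $G$ is even. It follows that $G(a)/\cosh(\pi a/2)$ is non-increasing on $[0,\mu)$, so that
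$$
G(a)\le G(0)\cosh(\pi/2)\le3G(0),\qquad |a|<\mu.
$$
It remains to integrate \eqref{vh} against $\kappa_n$.
\end{proof}

The third lemma bounds these integrals by a single value of the resolvent. This will allow us to sum over $n$.

\begin{lemma}\label{local}
Let $0<\mu\le1$, $0<\delta\le1$, and suppose that $m\ge\mu$ on $I_n$. If $\delta-\mu\le a\le\delta$, then $a+iI_n\subset\varrho(A)$, and
$$
\int_{I_n}\|R(a+is)x\|^2\kappa_n(s)\,ds\le\frac{CK^2}{\delta}\|R(1+in)x\|^2,\qquad x\in H,
$$
with an absolute constant $C$. The same holds with $R(\cdot)^*$ in place of $R(\cdot)$ on both sides.
\end{lemma}

\begin{proof}
Let $z=R(1+in)x$. For $0<b\le1$ and $s\in I_n$, the resolvent identity gives
$$
R(b+is)x=z+\bigl(1-b+i(n-s)\bigr)R(b+is)z.
$$
By Lemma \ref{planch},
\begin{equation}\label{right}
\int_{I_n}\|R(b+is)x\|^2\,ds\le4\|z\|^2+\frac{4\pi K^2}b\|z\|^2\le\frac{17K^2}{b}\|z\|^2.
\end{equation}
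This proves the claim for $a\ge\delta/3$.

Let $a<\delta/3$. If $a\le0$, then $\mu-|a|\ge\delta$. If $a>0$, then $\mu-|a|\ge\delta-2a>\delta/3$. In both cases Lemma \ref{key} applies. Since $R(is)=(I+\mu R(is))R(\mu+is)$, we have $\|R(is)x\|\le2\|R(\mu+is)x\|$ on $I_n$. Hence
$$
\int_{I_n}\|R(a+is)x\|^2\kappa_n(s)\,ds\le\frac{144\mu}{\delta}\int_{I_n}\|R(\mu+is)x\|^2\,ds,
$$
and we use \eqref{right} with $b=\mu$.

For the last assertion, note that $R(\lambda)^*=R(\bar\lambda,A^*)$, and apply the above to the adjoint semigroup and the interval $I_{-n}$.
\end{proof}

We can now compare $\TT$ with a diagonal semigroup. Let $\nu$ be a complex measure on $[0,\infty)$ with $\int e^\tau d|\nu|(\tau)<\infty$, and put
$$
f(\lambda)=\int e^{\lambda\tau}\,d\nu(\tau)\quad(\Re\lambda\le1),\qquad f(A)x=\int T(\tau)x\,d\nu(\tau).
$$
For $n\in\Z$, define
$$
f_n=\sup\{|f(\lambda)|:\Re\lambda\le1,\ \Im\lambda\in I_n\},\qquad
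m_n=\min\Bigl\{1,\min_{|s-n|\le2}m(s)\Bigr\}.
$$

\begin{theorem}\label{dom}
There is an absolute constant $C$ such that for all $x\in H$ and $t\ge1$,
\begin{equation}\label{domin}
\|T(t)f(A)x\|^2\le CK^6\sum_{n\in\Z}f_n^2\,e^{-2tm_n}\,\|R(1+in)x\|^2.
\end{equation}
\end{theorem}

\begin{proof}
Fix $x,y\in H$ and $t\ge1$. Put
$$
\delta=\frac1{2t},\qquad \xi_n=\|R(1+in)x\|,\qquad\eta_n=\|R(1+in)^*y\|.
$$
As in \cite{Go99}, \cite{SF00} and \cite{BT10}, we start from the inversion formula
$$
\tau\langle T(\tau)x,y\rangle=\frac1{2\pi}\int_\R e^{(\delta+is)\tau}\langle R(\delta+is)^2x,y\rangle\,ds,\qquad\tau>0.
$$
The integral converges absolutely, by Lemma \ref{planch} for $A$ and $A^*$. Replace $\tau$ by $t+\tau$, divide by $t+\tau$, and integrate against $d\nu(\tau)$. This gives
\begin{equation}\label{repr}
\langle T(t)f(A)x,y\rangle=\frac1{2\pi}\int_\R\Psi(\delta+is)\,ds,
\end{equation}
where $\Psi(\lambda)=F(\lambda)\langle R(\lambda)^2x,y\rangle$ and
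$$
F(\lambda)=\int\frac{e^{\lambda(t+\tau)}}{t+\tau}\,d\nu(\tau)=\int_0^\infty e^{t(\lambda-u)}f(\lambda-u)\,du.
$$
The function $F$ is holomorphic for $\Re\lambda<1$, and
$$
|F(a+is)|\le t^{-1}e^{ta}f_n,\qquad a<1,\ s\in I_n.
$$

Let $\mu_n=\min\{1,\min_{I_n}m\}$, so that $m_n=\min\{\mu_{n-1},\mu_n,\mu_{n+1}\}$. By Lemma \ref{local}, $\Psi$ is holomorphic in a neighbourhood of the rectangle
$$
P_n=\{a+is:\delta-\mu_n\le a\le\delta,\ s\in I_n\}.
$$
We have $|\langle R(\lambda)^2x,y\rangle|\le\|R(\lambda)x\|\,\|R(\lambda)^*y\|$. Hence the same lemma and the Cauchy--Schwarz inequality yield
\begin{equation}\label{star}
\int_{I_n}|\Psi(a+is)|\kappa_n(s)\,ds\le CK^2f_ne^{ta}\xi_n\eta_n,\qquad\delta-\mu_n\le a\le\delta.
\end{equation}

The functions $\phi_n=\kappa_n^2$ are of class $C^1$. They satisfy $\sum_n\phi_n=1$, $\phi_n\le\kappa_n$ and $|\phi_n'|\le\pi\kappa_n$. Since $\partial_a\Psi(a+is)=-i\partial_s\Psi(a+is)$, integration by parts gives
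$$
\frac d{da}\int_{I_n}\phi_n(s)\Psi(a+is)\,ds=i\int_{I_n}\phi_n'(s)\Psi(a+is)\,ds.
$$
Integrating over $\delta-\mu_n\le a\le\delta$ and summing over $n$, we get
\begin{multline}\label{shift}
\int_\R\Psi(\delta+is)\,ds=\sum_n\int_{I_n}\phi_n(s)\Psi(\delta-\mu_n+is)\,ds\\
+i\sum_n\iint_{P_n}\phi_n'(s)\Psi(a+is)\,ds\,da.
\end{multline}
All sums and integrals here converge absolutely by \eqref{star}, because $(f_n)$ is bounded and $\sum_n\xi_n\eta_n<\infty$.

By \eqref{star}, the $n$-th term of the first sum has modulus at most $CK^2f_ne^{-tm_n}\xi_n\eta_n$. In the second sum, the integrals over the overlaps $P_n\cap P_{n+1}$ cancel, since $\phi_n'+\phi_{n+1}'=0$ on $[n,n+1]$. The remaining set $P_n\setminus(P_{n-1}\cup P_{n+1})$ lies in the half-plane $a\le\delta-m_n$. By \eqref{star} again, its contribution has modulus at most
$$
CK^2f_n\xi_n\eta_n\int_{-\infty}^{\delta-m_n}e^{ta}\,da\le CK^2f_ne^{-tm_n}\xi_n\eta_n.
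$$
Thus \eqref{repr} and \eqref{shift} imply that
$$
|\langle T(t)f(A)x,y\rangle|\le CK^2\sum_nf_ne^{-tm_n}\xi_n\eta_n.
$$
Finally, $\sum_n\eta_n^2\le4K^2\|y\|^2$ by Lemma \ref{planch} for $A^*$, and \eqref{domin} follows from the Cauchy--Schwarz inequality.
\end{proof}

For $\beta>0$, put
$$
r_\beta(t)=\sup_{s\ge1}s^{-\beta}e^{-t/M(s)}.
$$
For $N\ge1$, we have $r_1(t)\le1/N$ if and only if $M(s)\log(N/s)\le t$ for all $s\in[1,N]$, that is, if and only if $M_{\max}(N)\le t$. Hence
$$
r_1(t)=\frac1{M_{\max}^{-1}(t)},\qquad r_\beta(t)=r_1(t/\beta)^\beta.
$$
The following theorem is our main result.

\begin{theorem}\label{main}
Let $\TT$ be a bounded $C_0$-semigroup on a Hilbert space $H$, with generator $A$ such that $i\R\subset\varrho(A)$, and let $\beta>0$.
\begin{enumerate}
\item[(i)] Inequality \eqref{pointwise} holds with an absolute constant $C$.
\item[(ii)] If \eqref{res} holds, then
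$$
\|T(t)(-A)^{-\beta}\|={\rm O}(r_\beta(t)),\qquad t\to\infty.
$$
In particular, \eqref{mmax} holds.
\item[(iii)] If \eqref{res} holds and $M$ is unbounded, then
$$
\|T(t)(-A)^{-\beta}x\|={\rm o}(r_\beta(t)),\qquad t\to\infty,\ x\in H.
$$
\end{enumerate}
\end{theorem}

\begin{proof}
We apply Theorem \ref{dom} with $d\nu(\tau)=\Gamma(\beta)^{-1}\tau^{\beta-1}e^{-2\tau}d\tau$. Then $f(\lambda)=(2-\lambda)^{-\beta}$ and $f(A)=(2-A)^{-\beta}$. Since $\max\{1,|n|-1\}\ge(|n|+2)/4$, we have
$$
f_n\le4^\beta(|n|+2)^{-\beta}.
$$

(i) Here $\beta=1$. Inequality \eqref{pointwise} is invariant under the replacement of $A$ by $cA$, $c>0$. So we may assume that $\|A^{-1}\|=1$, that is, $m(0)=1$. Let $r(t)$ be the supremum in \eqref{pointwise}. Then $r(t)\ge e^{-t}$, and the claim is trivial for $t\le1$.

Let $t\ge1$. If $m_n=1$, then $f_ne^{-tm_n}\le2r(t)$. Otherwise $m_n=m(s)$ for some $s$ with $|s|\le|n|+2$, and then $f_ne^{-tm_n}\le6r(t)$. By Theorem \ref{dom} and Lemma \ref{planch},
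$$
\|T(t)(2-A)^{-1}\|\le CK^4r(t).
$$
It remains to note that $A^{-1}=(2-A)^{-1}(2A^{-1}-I)$ and $\|2A^{-1}-I\|\le3$.

(ii), (iii) Let $c=\min\{1,M(0)\}$. Replace $A$ by $cA$ and $M(s)$ by $c^{-1}M(s/c)$. This changes $T(t)$ to $T(ct)$, and $r_\beta(t)$ to a function not exceeding $c^{-\beta}r_\beta(ct)$. So we may assume that $M\ge1$. Then $m_n\ge1/M(|n|+2)$.

The operators $(-A)^\beta$ and $(2-A)^\beta$ have the same domain \cite[Section 3.1]{Ha06}. Hence $V=(2-A)^\beta(-A)^{-\beta}$ is bounded. Applying Theorem \ref{dom} to $Vx$, we obtain
\begin{equation}\label{orbit}
\|T(t)(-A)^{-\beta}x\|^2\le C\sum_{n\in\Z}w_n(t)^2\xi_n^2,\qquad t\ge1,
\end{equation}
where
$$
w_n(t)=(|n|+2)^{-\beta}e^{-t/M(|n|+2)},\qquad\xi_n=\|R(1+in)Vx\|.
$$
We have $\sum_n\xi_n^2\le C\|x\|^2$ and $w_n(t)\le r_\beta(t)$, which proves (ii).

If $M$ is unbounded, then for each $n$ there is $s\ge1$ with $M(s)>M(|n|+2)$. Hence $w_n(t)/r_\beta(t)\to0$ as $t\to\infty$. Now (iii) follows from \eqref{orbit} by dominated convergence.
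\end{proof}

\begin{remark}\label{normal}
The rate in (ii) is attained for every $M$. Let $A$ be multiplication on $L^2(1,\infty)$ by
$$
\lambda(u)=-\frac1{M(u)}+i\Bigl(u+\frac1{M(0)}\Bigr),\qquad u>1.
$$
If $|s|\ge u$, then $|is-\lambda(u)|\ge1/M(u)\ge1/M(|s|)$. If $|s|<u$, then $|is-\lambda(u)|\ge1/M(0)\ge1/M(|s|)$. Thus \eqref{res} holds. Since $|\lambda(u)|\le Cu$, we have $\|T(t)(-A)^{-\beta}\|\ge c\,r_\beta(t)$ for all $t\ge0$.

Furthermore, \eqref{pointwise} is a two-sided estimate whenever $m(s)={\rm dist}(is,\sigma(A))$ for all $s$. Indeed, a point $\lambda\in\sigma(A)$ nearest to $is$ is an approximate eigenvalue. It satisfies $\Re\lambda\ge-m(s)$ and $|\lambda|\le|s|+m(s)\le m(0)+2|s|$. Hence
$$
\|T(t)A^{-1}\|\ge\frac{e^{-tm(s)}}{m(0)+2|s|}.
$$
\end{remark}

\begin{remark}
Suppose that $M$ has positive increase, and let $N=M^{-1}(t)$. For $1\le s\le N$,
$$
s^{-1}e^{-t/M(s)}\le N^{-1}(N/s)\exp\bigl(-c(N/s)^\alpha\bigr)\le C/N.
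$$
Thus $r_1(t)\le C/M^{-1}(t)$, and Theorem \ref{main} contains Theorem \ref{rss}(a) and the decay estimates of \cite[Theorem 2.4]{BT10}. On the other hand, if $M(s)=(\log s)^\gamma$ for large $s$, with $\gamma>0$, then we get the optimal bound
$$
\|T(t)A^{-1}\|={\rm O}\Bigl(\exp\bigl(-(1+\gamma)\gamma^{-\gamma/(1+\gamma)}t^{1/(1+\gamma)}\bigr)\Bigr).
$$
The case $0\in\sigma(A)$, which is also studied in \cite{BCT16} and \cite{RSS19}, is not covered by our results.
\end{remark}

Next we add a stronger decay property to the equivalent conditions of \cite[Theorem 2.4]{BT10}.

\begin{corollary}\label{poly}
Let $\TT$ be as in Theorem {\rm\ref{main}}, and let $\alpha,\beta>0$ and $2\le q<\infty$. Then $\|R(is,A)\|={\rm O}(|s|^\alpha)$ as $|s|\to\infty$ if and only if
\begin{equation}\label{lq}
\int_0^\infty\Bigl(t^{\beta/\alpha}\|T(t)(-A)^{-\beta}x\|\Bigr)^q\,\frac{dt}t\le C\|x\|^q,\qquad x\in H.
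\end{equation}
\end{corollary}

\begin{proof}
Suppose that \eqref{res} holds with $M(s)=C(1+s)^\alpha$, $C\ge1$. The integral over $(0,1)$ is estimated trivially. A change of variable shows that
$$
\sup_n\int_0^\infty\bigl(t^{\beta/\alpha}w_n(t)\bigr)^q\,\frac{dt}t<\infty.
$$
Hence \eqref{lq} follows from \eqref{orbit} and Minkowski's inequality in $L^{q/2}(dt/t)$.

Conversely, $\|T(t)z\|\le K\|T(\tau)z\|$ for $t/2\le\tau\le t$. Therefore \eqref{lq} gives $\|T(t)(-A)^{-\beta}\|={\rm O}(t^{-\beta/\alpha})$. By \cite[Proposition 3.1]{BEPS06}, this is equivalent to $\|T(t)A^{-1}\|={\rm O}(t^{-1/\alpha})$, which implies the resolvent bound by \cite{BD08}.
\end{proof}

\begin{remark}
For $\beta=\alpha/q$, inequality \eqref{lq} reads
$$
\int_0^\infty\|T(t)(-A)^{-\alpha/q}x\|^q\,dt\le C\|x\|^q.
$$
Wakaiki \cite[Section 3]{Wa22} asked whether this follows from $\|T(t)A^{-1}\|={\rm O}(t^{-1/\alpha})$, and proved it for a class of multiplication semigroups. On Hilbert spaces the answer is thus positive for $q\ge2$. It is negative for $q<2$. Indeed, let $Ae_k=(i2^k-2^{-k\alpha})e_k$, $k\ge1$, on $\ell^2$. Then $\|R(is,A)\|={\rm O}(|s|^\alpha)$, while the interval $[2^{k\alpha},2^{(k+1)\alpha}]$ contributes at least $c|x_k|^q$ to the integral.
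\end{remark}

\section{Decay of multiplier semigroups}\label{mult}

In this section $1\le p<2$, and constants depend only on $p$. We construct contraction semigroups whose resolvents are bounded uniformly in $n$, but which take time of order $n$ to damp a vector of frequency $2^n$.

\begin{proposition}\label{block}
There is $C_0>0$ with the following property. For every $n\ge2$ there are a finite $\ell^p$-sum $Z_n$ of copies of $L^p(\T)$, a generator $B_n$ of a contraction $C_0$-semigroup on $Z_n$ with $i\R\subset\varrho(B_n)$, and a unit vector $z_n\in D(B_n)$ such that
\begin{align}
\|R(is,B_n)\|&\le C_0,&&s\in\R,\label{b1}\\
\|R(is,B_n)\|&\le3/|s|,&&|s|\ge32\cdot8^n,\label{b2}\\
\|B_nz_n\|&\le C_02^n,\label{b3}\\
\|e^{tB_n}z_n\|&\ge1/2,&&0\le t\le n/C_0.\label{b4}
\end{align}
\end{proposition}

The idea is that a long product of multipliers may have norm one on $L^p$ although its symbol is exponentially small. This is related to the Wiener--Pitt phenomenon, studied on $L^p$ by Zafran \cite{Zaf73}. We need the norm to be exactly one, and for this we use the Rudin--Shapiro recursion \cite{Ru59}.

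Let $\T=\R/2\pi\Z$ carry normalized Lebesgue measure. Put $Y=L^p(\T)\oplus_pL^p(\T)$ and $\theta=2^{1/2-1/p}<1$. For $j\ge1$, define $U_j:Y\to Y$ by
$$
U_j(u,v)=2^{-1/p}\bigl(u+v(\cdot-2\pi2^{-j}),\ u-v(\cdot-2\pi2^{-j})\bigr).
$$
These operators commute with translations.

\begin{lemma}\label{rs}
\begin{enumerate}
\item[(a)] Each $U_j$ is a contraction.
\item[(b)] If $W$ is a product of $l\ge0$ of the operators $U_j$, and $Q$ is the scalar Fourier multiplier with symbol $b\in\ell^2(\Z)$, then $\|QW\|\le2\theta^l\|b\|_{\ell^2}$.
\item[(c)] For every $n$ there is a smooth unit vector $g\in Y$ with $\|g'\|\le C2^n$, $\|g''\|\le C4^n$, and $\|U_j\cdots U_1g\|=1$ for $1\le j\le n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For complex numbers $u,v$ we have
$$
|u+v|^p+|u-v|^p\le2\bigl(|u|^2+|v|^2\bigr)^{p/2}\le2\bigl(|u|^p+|v|^p\bigr),
$$
with equality throughout when $uv=0$.

(b) At each frequency, the symbol of $U_j$ is $\theta$ times a unitary $2\times2$ matrix. Hence each of the four entries of the symbol of $QW$ has $\ell^2$-norm at most $\theta^l\|b\|_{\ell^2}$. The corresponding convolution kernel has the same bound in $L^2(\T)$, and therefore in $L^1(\T)$. A $2\times2$ matrix of operators of norm at most $\gamma$ has norm at most $2\gamma$ on $Y$.

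(c) Fix a non-zero $\psi\in C_c^\infty(0,2\pi)$. Let both components of $g$ be equal to $\psi(2^nx)$ on $[0,2\pi)$, multiplied by a constant chosen so that $\|g\|=1$. The bounds on $g'$ and $g''$ follow by scaling. Let
$$
E_j=(0,2\pi2^{-n})+2\pi2^{-j}\Z\subset\T,\qquad0\le j\le n.
$$
For $1\le j\le n$, the set $E_j$ is the disjoint union of $E_{j-1}$ and $E_{j-1}+2\pi2^{-j}$. Thus, if $(u,v)$ vanishes outside $E_{j-1}$, then $U_j(u,v)$ vanishes outside $E_j$. It also has the same norm as $(u,v)$, by the equality case in (a). Since $g$ vanishes outside $E_0$, the claim follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition~{\rm\ref{block}}]
Let $Z_n$ be the $\ell^p$-sum of $n+1$ copies of $Y$, and let
$$
S(y_0,\dots,y_n)=(0,U_1y_0,\dots,U_ny_{n-1}).
$$
Then $\|S\|\le1$, $S^{n+1}=0$, and $S$ commutes with translations. Let $\partial$ denote differentiation on $\T$, and let $\e=8^{-n}$. We define
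$$
B_n=\partial+\e\partial^2+S-I
$$
on the elements of $Z_n$ with components in $W^{2,p}(\T)$. This operator generates the product of the three commuting contraction semigroups $e^{t\partial}$, $e^{t\e\partial^2}$ and $e^{t(S-I)}$.

Fix $s\in\R$, and put $\lambda=1+is$. The operator $Q=R(\lambda,\partial+\e\partial^2)$ is the scalar multiplier with symbol $1/d_k$, where $d_k=1+\e k^2+i(s-k)$. It commutes with the nilpotent operator $S$. Hence $is\in\varrho(B_n)$, and
$$
R(is,B_n)=\sum_{l=0}^nQ^{l+1}S^l.
$$
The operator $S^l$ shifts the coordinates by $l$ and applies to each of them a product of $l$ of the $U_j$. Since $|d_k|\ge1$, Lemma \ref{rs}(b) gives
$$
\|Q^{l+1}S^l\|\le2\theta^l\Bigl(\sum_{k\in\Z}\frac1{1+(s-k)^2}\Bigr)^{1/2}\le C\theta^l.
$$
This proves \eqref{b1}.

Next, let $\omega=(\lambda/\e)^{1/2}$ be the principal root, so that $\Re\omega\ge|\omega|/\sqrt2$. The operator $Q_0=R(\lambda,\e\partial^2)$ acts on periodic functions by convolution over $\R$ with $e^{-\omega|x|}/(2\e\omega)$. Taking the $L^1(\R)$-norms of this kernel and of its derivative, we find that
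$$
\|Q_0\|\le\frac{\sqrt2}{|s|},\qquad\|\partial Q_0\|\le\Bigl(\frac2{\e|s|}\Bigr)^{1/2}.
$$
If $|s|\ge32/\e$, then $\|(\partial+S)Q_0\|\le1/2$. Now \eqref{b2} follows from
$$
R(is,B_n)=Q_0\bigl(I-(\partial+S)Q_0\bigr)^{-1}.
$$

Finally, take $g$ from Lemma \ref{rs}(c). Put $g_0=g$ and $g_j=U_j\cdots U_1g$. Then $\|g_j\|=1$, $\|g_j'\|\le\|g'\|$ and $\|g_j''\|\le\|g''\|$. Let
$$
z=\bigl(\min\{j,n-j\}\,g_j\bigr)_{j=0}^n,\qquad z_n=z/\|z\|.
$$
We have $\|z\|^p\ge cn^{p+1}$ and $\|Sz-z\|^p\le n$. Therefore
$$
\|Sz_n-z_n\|\le C/n,\qquad\|\partial z_n\|\le C2^n,\qquad\|\e\partial^2z_n\|\le C2^{-n}.
$$
This gives \eqref{b3}. Moreover, $\widetilde B=\e\partial^2+S-I$ generates a contraction semigroup, and $\|\widetilde Bz_n\|\le C/n$. Since translations are isometries,
$$
\|e^{tB_n}z_n\|=\|e^{t\widetilde B}z_n\|\ge1-t\|\widetilde Bz_n\|\ge1-Ct/n,
$$
and \eqref{b4} follows.
\end{proof}

\section{Decay of $L^p$ semigroups}\label{Lp}

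We now rescale the operators $B_n$, move them up the imaginary axis, and take their direct sum. This way of combining blocks goes back to Zabczyk \cite{Zab75}.

\begin{theorem}\label{lp}
Let $1\le p<\infty$, $p\ne2$, and let $M:[0,\infty)\to(0,\infty)$ be continuous and non-decreasing. There are a contraction $C_0$-semigroup $\TT$ on $L^p(0,1)$, whose generator $A$ satisfies \eqref{res}, and constants $c,C>0$ such that
$$
\|T(t)A^{-1}\|\ge\frac c{M_{\log}^{-1}(Ct)}
$$
for all large $t$.
\end{theorem}

\begin{proof}
On a reflexive space, the adjoint of a $C_0$-semigroup is a $C_0$-semigroup, and passing to adjoints preserves all the norms in question. So we may assume that $1\le p<2$.

Let $N$ run through the sufficiently large powers of $2$. Put $L=M(N)/C_0$, and let $n=n(N)$ be the largest integer with $32\cdot8^n\le LN$. Since $M\ge M(0)>0$, for large $N$ we have $n\ge2$, $3/N\le M(0)$, and
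\begin{equation}\label{nlog}
\log(1+M(N))+\log(1+N)\le Cn.
\end{equation}
On $Z_n$, consider the operator
$$
A_N=2iN+L^{-1}B_n.
$$
It generates a contraction semigroup, and
$$
R(is,A_N)=L\,R\bigl(iL(s-2N),B_n\bigr).
$$
If $|s|\ge N$, then \eqref{b1} gives $\|R(is,A_N)\|\le M(N)\le M(|s|)$. If $|s|<N$, then $L|s-2N|\ge LN\ge32\cdot8^n$, and \eqref{b2} gives $\|R(is,A_N)\|\le3/N\le M(|s|)$.

Let $X$ be the $\ell^p$-sum of the spaces $Z_{n(N)}$. It is the $L^p$-space of a countable disjoint union of circles, and so is isometric to $L^p(0,1)$. The direct sum $\TT$ of the semigroups $e^{tA_N}$ is a contraction $C_0$-semigroup on $X$. The resolvent bounds above are uniform in $N$, so its generator $A$ satisfies \eqref{res}.

By \eqref{b3} and the inequality $2^n\le LN$, we have $\|A_Nz_n\|\le(2+C_0)N$. By \eqref{b4}, $\|e^{tA_N}z_n\|\ge1/2$ for $t\le Ln/C_0$. By \eqref{nlog}, $Ln/C_0\ge M_{\log}(N)/C_1$ with $C_1$ independent of $N$. Therefore
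$$
\|T(t)A^{-1}\|\ge\frac{\|e^{tA_N}z_n\|}{\|A_Nz_n\|}\ge\frac1{2(2+C_0)N},\qquad0\le C_1t\le M_{\log}(N).
$$
Given a large $t$, we choose $N$ with $M_{\log}^{-1}(C_1t)\le N<2M_{\log}^{-1}(C_1t)$, and the theorem follows.
\end{proof}

\begin{remark}
Let $M(s)=(1+s)^\alpha$. By Theorems \ref{bd} and \ref{lp}, for every $p\in[1,\infty)$, $p\ne2$, there is a contraction semigroup on $L^p(0,1)$ satisfying \eqref{res} and
$$
c\Bigl(\frac{\log t}t\Bigr)^{1/\alpha}\le\|T(t)A^{-1}\|\le C\Bigl(\frac{\log t}t\Bigr)^{1/\alpha}
$$
for all large $t$. Thus the power of the logarithm does not decrease as $p\to2$.

Unlike \cite{DS19}, Theorem \ref{lp} requires no regularity or growth condition on $M$, and gives a lower bound at all large times. On the other hand, the examples of \cite{DS19} have the constant $1$ in front of $t$, and this constant matters for slowly growing $M$. We have not determined its best value on $L^p$ for $p\ne2$.
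\end{remark}

\begin{thebibliography}{99}

\bibitem{BEPS06} A. B\'atkai, K.-J. Engel, J. Pr\"uss, R. Schnaubelt, \emph{Polynomial stability of operator semigroups}, Math. Nachr. \textbf{279} (2006), 1425--1440.

\bibitem{BBT16} C. J. K. Batty, A. Borichev, Y. Tomilov, \emph{$L^p$-tauberian theorems and $L^p$-rates for energy decay}, J. Funct. Anal. \textbf{270} (2016), 1153--1201.

\bibitem{BCT16} C. J. K. Batty, R. Chill, Y. Tomilov, \emph{Fine scales of decay of operator semigroups}, J. Eur. Math. Soc. \textbf{18} (2016), 853--929.

\bibitem{BD08} C. J. K. Batty, T. Duyckaerts, \emph{Non-uniform stability for bounded semi-groups on Banach spaces}, J. Evol. Equ. \textbf{8} (2008), 765--780.

\bibitem{BT10} A. Borichev, Y. Tomilov, \emph{Optimal polynomial decay of functions and operator semigroups}, Math. Ann. \textbf{347} (2010), 455--478.

\bibitem{CST20} R. Chill, D. Seifert, Y. Tomilov, \emph{Semi-uniform stability of operator semigroups and energy decay of damped waves}, Philos. Trans. Roy. Soc. A \textbf{378} (2020); arXiv:2007.04711.

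\bibitem{DS19} G. Debruyne, D. Seifert, \emph{Optimality of the quantified Ingham--Karamata theorem for operator semigroups with general resolvent growth}, Arch. Math. \textbf{113} (2019); arXiv:1812.10978.

\bibitem{Go99} A. M. Gomilko, \emph{Conditions on the generator of a uniformly bounded $C_0$-semigroup}, Funct. Anal. Appl. \textbf{33} (1999), 294--296.

\bibitem{Ha06} M. Haase, \emph{The functional calculus for sectorial operators}, Birkh\"auser, Basel, 2006.

\bibitem{HS21} B. Helffer, J. Sj\"ostrand, \emph{Improving semigroup bounds with resolvent estimates}, Integral Equations Operator Theory \textbf{93} (2021); arXiv:2103.06792.

\bibitem{RSS19} J. Rozendaal, D. Seifert, R. Stahn, \emph{Optimal rates of decay for operator semigroups on Hilbert spaces}, Adv. Math. \textbf{346} (2019), 359--388.

\bibitem{RV18} J. Rozendaal, M. Veraar, \emph{Stability theory for semigroups using $(L^p,L^q)$ Fourier multipliers}, J. Funct. Anal. \textbf{275} (2018), 2845--2894.

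\bibitem{Ru59} W. Rudin, \emph{Some theorems on Fourier coefficients}, Proc. Amer. Math. Soc. \textbf{10} (1959), 855--859.

\bibitem{SF00} D.-H. Shi, D.-X. Feng, \emph{Characteristic conditions of the generation of $C_0$ semigroups in a Hilbert space}, J. Math. Anal. Appl. \textbf{247} (2000), 356--376.

\bibitem{Wa22} M. Wakaiki, \emph{Decay of operator semigroups, infinite-time admissibility, and related resolvent estimates}, arXiv:2212.00315.

\bibitem{We21} D. Wei, \emph{Diffusion and mixing in fluid flow via the resolvent estimate}, Sci. China Math. \textbf{64} (2021), 507--518.

\bibitem{Zab75} J. Zabczyk, \emph{A note on $C_0$-semigroups}, Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom. Phys. \textbf{23} (1975), 895--898.

\bibitem{Zaf73} M. Zafran, \emph{On the spectra of multipliers}, Pacific J. Math. \textbf{47} (1973), 609--626.

\end{thebibliography}

\end{document}
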